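\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

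\begin{document}

\title{Stein--Tomas estimates for quadratic manifolds and their cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical exponent for $L^2$ Fourier restriction to every quadratic manifold, of any dimension and codimension, and to its conical extension. In particular, the best possible Stein--Tomas range is attained, up to the endpoint, precisely by the well-curved quadratic manifolds. This proves a conjecture of Cao--Li--Miao--Pang. The estimates extend to smooth manifolds, and they give sharp square function and multi-parameter local smoothing estimates. The proof is an entropy argument for a randomly chosen wave packet.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines, up to the endpoint, the range of $L^2$ restriction estimates for quadratic manifolds and the cones over them. Let $A_1,\ldots,A_l \in \mathrm{Sym}(\R^d)$ and
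\begin{equation*}
Q:\R^d \to \R^l, \quad Q(\xi) = \tfrac12 \big( \langle \xi, A_1 \xi \rangle, \ldots, \langle \xi, A_l \xi \rangle \big).
\end{equation*}
We put $n=d+l$ and $A(t) = \sum_j t_j A_j$. The extension operator of the manifold $M_Q = \{(\xi,Q(\xi)) : \xi \in B_d(0,1)\}$ is
\begin{equation*}
E_Q f(x,t) = \int_{B_d(0,1)} e^{i(\langle x,\xi\rangle + \langle t, Q(\xi)\rangle)} f(\xi)\, d\xi, \quad (x,t) \in \R^d \times \R^l,
\end{equation*}
and we ask for which $p$
\begin{equation}
\label{eq:ST}
\| E_Q f \|_{L^p(\R^n)} \lesssim \| f \|_{L^2}.
\end{equation}

\subsection{Restriction estimates for quadratic manifolds}

Parabolic scaling shows that $p \geq 2+4l/d$ is necessary. For hypersurfaces the problem was solved by Tomas and Stein \cite{Tomas,Stein}, Strichartz \cite{Strichartz}, and Greenleaf \cite{Greenleaf}: if $l=1$ and $A_1$ has rank $k$, then \eqref{eq:ST} holds exactly for $p \geq 2+4/k$.

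In higher codimension, Christ \cite{Christ} and Mockenhaupt \cite{Mockenhaupt} obtained \eqref{eq:ST} for $p>2+4l/d$ provided that
\begin{equation*}
\int_{\mathbb{S}^{l-1}} |\det A(t)|^{-\gamma} \, d\sigma(t) < \infty \quad \text{for all } 0<\gamma < l/d.
\end{equation*}
The manifold given by all quadratic monomials was treated by Bak--Lee \cite{BakLee} and Oberlin \cite{Oberlin}, and the case $(d,l)=(3,2)$ by Cao--Miao--Wang \cite{CaoMiaoWang}. Guo--Oh--Zhang--Zorin-Kranich \cite{GOZZ} computed the decoupling exponents of every $Q$. These do not settle \eqref{eq:ST}: already for the hyperbolic paraboloid, $\ell^2$-decoupling loses a power at the Stein--Tomas exponent.

Gressman \cite{Gressman} constructed an affine invariant measure on submanifolds of any codimension. A manifold is called \emph{well-curved} if the density of this measure does not vanish. For $M_Q$ this means (see Section \ref{section:Knapp})
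\begin{equation}
\label{eq:WellCurved}
\inf_{g \in SL_d(\R)} \det G(g) > 0, \quad G(g) = \big( \tr ( g^t A_i g \, g^t A_j g) \big)_{1 \leq i,j \leq l}.
\end{equation}
Cao--Li--Miao--Pang \cite[Conjecture~1.16]{CLMP} conjectured that \eqref{eq:ST} holds for all $p>2+4l/d$ if and only if $M_Q$ is well-curved. Necessity is known for all $l$, and sufficiency for $l \leq 2$; see \cite[Theorem~1.2]{CLMP} and the work of Dendrinos--Musta\c{t}\u{a}--Vitturi \cite{DMV}.

The following number turns out to govern \eqref{eq:ST} for every $Q$, well-curved or not.

\begin{definition}
Let $A_1,\ldots,A_l$ be linearly independent. For $g \in GL_d(\R)$ let $B_1,\ldots,B_l$ be a basis of $\mathrm{span}\{g^t A_j g\}$ with $\tr(B_iB_j) = \delta_{ij}$. The matrix $S(g) = \sum_j B_j^2$ does not depend on the basis. We define
\begin{equation*}
\kappa(Q) = \kappa(A_1,\ldots,A_l) = \inf_{g \in GL_d(\R)} \| S(g) \|,
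\end{equation*}
where $\|\cdot\|$ is the operator norm. For linearly dependent matrices we set $\kappa = \infty$.
\end{definition}

Since $\tr S(g) = l$, we always have $\kappa(Q) \geq l/d$.

\begin{theorem}[Stein--Tomas estimates for quadratic manifolds]
\label{thm:Quadratic}
For every $Q$, the estimate \eqref{eq:ST} holds if $p > 2+4\kappa(Q)$ and fails if $p<2+4\kappa(Q)$.
\end{theorem}

\begin{corollary}
\label{cor:Conjecture}
The estimate \eqref{eq:ST} holds for all $p > 2+4l/d$ if and only if $M_Q$ is well-curved.
\end{corollary}

\begin{remark}
Our argument does not decide the endpoint $p=2+4\kappa(Q)$.
\end{remark}

\subsection{Restriction estimates for cones and smooth manifolds}

The proof uses only the second fundamental form, and we carry it out for arbitrary smooth graphs.

\begin{theorem}[Stein--Tomas estimates for smooth manifolds]
\label{thm:Smooth}
Let $\Phi = (\Phi_1,\ldots,\Phi_l)$ be smooth near a compact set $\Omega \subseteq \R^d$, and let
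\begin{equation*}
p > 2 + 4 \sup_{\xi \in \Omega} \kappa\big(\partial^2 \Phi_1(\xi),\ldots,\partial^2 \Phi_l(\xi)\big).
\end{equation*}
Then $E f(x,t) = \int_\Omega e^{i(\langle x,\xi\rangle + \langle t,\Phi(\xi)\rangle)} f(\xi)\, d\xi$ satisfies $\|Ef\|_{L^p(\R^n)} \lesssim \|f\|_{L^2}$.
\end{theorem}

If the Hessians satisfy \eqref{eq:WellCurved} at every point, the range is $p>2+4l/d$. Up to the endpoint, no manifold of this dimension and codimension does better. Another special case is the conical extension
\begin{equation*}
\mathcal{C}M_Q = \{ (\xi, Q(\xi)/h, h) : \xi \in B_d(0,1), \; h \in [1/2,1] \} \subseteq \R^{n+1},
\end{equation*}
which was studied by Schippa \cite{Schippa}.

\begin{corollary}[Stein--Tomas estimates for conical extensions]
\label{cor:Cone}
The extension operator of $\mathcal{C}M_Q$ is bounded from $L^2$ to $L^p(\R^{n+1})$ if $p>2+4\kappa(Q)$, and unbounded if $p<2+4\kappa(Q)$.
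\end{corollary}

\subsection{Square function and local smoothing estimates}

In \cite{Schippa}, $L^4$-square function estimates were shown for manifolds whose tangent spaces are pairwise transverse, with an application to multi-parameter local smoothing. In the Stein--Tomas range we obtain sharp estimates of both kinds without any transversality. Let $\Theta_\delta$ be the usual covering of the $\delta$-neighborhood of $M_Q$ by boxes with $d$ sides of length $\sim\delta^{1/2}$ and $l$ sides of length $\sim\delta$.

\begin{theorem}[Square function and local smoothing estimates]
\label{thm:Applications}
Let $2+4\kappa(Q)<p<\infty$.
\begin{itemize}
\item[(i)] For $F_\theta \in \mathcal{S}(\R^n)$ with $\supp \widehat{F_\theta} \subseteq \theta$ we have
\begin{equation*}
\big\| \sum_{\theta \in \Theta_\delta} F_\theta \big\|_{L^p(\R^n)} \lesssim \delta^{-(\frac d4 - \frac{n}{2p})} \big\| \big( \sum_{\theta \in \Theta_\delta} |F_\theta|^2 \big)^{\frac12} \big\|_{L^p(\R^n)},
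\end{equation*}
and the power of $\delta$ is optimal.
\item[(ii)] For $s>d-\frac{2n}{p}$ we have
\begin{equation*}
\| e^{i \langle t, Q(-i\nabla)\rangle} f \|_{L^p(\R^d \times [0,1]^l)} \lesssim \| f \|_{L^p_s(\R^d)}.
\end{equation*}
If $\det A(t) \not\equiv 0$, this fails for $s<d-\frac{2n}{p}$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{thm:Smooth} selects a random wave packet through a random point of a level set of $Ef$, and then compares entropies at many scales. Several of its ingredients are borrowed. Multiscale entropy, and the principle that a measure with small periods is locally uniform along them, follow Hochman--Shmerkin \cite{HochmanShmerkin} and Hochman \cite{Hochman}. We write entropy as the trace of a matrix through the identity of Guo--Shamai--Verd\'u \cite{GSV}. Pairing such a matrix with data in isotropic position is familiar from the Brascamp--Lieb inequality \cite{BCCT,CarlenCordero}. The number $\kappa$ and its relation to Knapp examples belong to the theory of Kempf--Ness \cite{KempfNess}; compare \cite{Gressman} and Derksen's $G$-stable rank \cite{Derksen}. The recent progress on local smoothing and restriction for positively curved hypersurfaces (see \cite{Wang}) is not used.

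\medskip

\emph{Outline of the paper.} Section \ref{section:Preliminaries} contains two lemmas on random vectors observed in Gaussian noise. Section \ref{section:Knapp} gives the necessary conditions, deduces Theorem \ref{thm:Quadratic} and both corollaries from Theorem \ref{thm:Smooth}, and lists examples. Theorem \ref{thm:Smooth} is proved in Section \ref{section:Proof}, and Theorem \ref{thm:Applications} in Section \ref{section:Applications}.

\smallskip

\textbf{Basic notation:}
\begin{itemize}
\item $[y]_r \in r\Z^d$ is obtained by rounding each coordinate of $y \in \R^d$ down to a multiple of $r$.
\item For symmetric matrices, $M \leq M'$ means that $M'-M$ is positive semidefinite. In a matrix inequality, $O(a)$ is a symmetric matrix of norm $O(a)$.
\item $H(\cdot \,|\, \cdot)$ and $I(\cdot\,;\cdot \,|\, \cdot)$ are conditional Shannon entropy and mutual information. For their basic properties, including the inequalities of Gibbs and Pinsker, see \cite{CoverThomas}.
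\end{itemize}

\section{Preliminaries}
\label{section:Preliminaries}

All random variables take finitely many values, except for a standard Gaussian vector $Z$ in $\R^d$, which is independent of all of them, and the expressions formed from $Z$. We identify a tuple of random variables with the $\sigma$-algebra it generates. If $U$ takes $O(1)$ values once $U'$ is known, then $H(\cdot\,|\,U') \leq H(\cdot\,|\,U) + O(1)$.

For a random vector $Y$ in $\R^d$, side information $\cG$, and $r>0$ define
\begin{equation*}
M_r(Y \,|\, \cG) = \E \Cov(Z \,|\, Y + rZ, \cG), \qquad \bM_{r_1}^{r_2}(Y \,|\, \cG) = \int_{r_1}^{r_2} M_r(Y\,|\,\cG) \frac{dr}{r}.
\end{equation*}
Thus $M_r$ is the smallest error covariance among all estimators of $Z$, or equivalently of $Y/r$, from the data $(Y+rZ,\cG)$. If $Y$ is spread uniformly over a subspace at scale $r$, then $M_r$ is essentially the projection onto this subspace.

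We shall use the Gaussian shift formula. If $h$ and $U$ are jointly independent of $Z$ and $|h| \leq \eta \lesssim 1$, then
\begin{equation}
\label{eq:Shift}
\E\, \varphi(Z+h,U) = \E [ \varphi(Z,U) \mathcal{L} ], \quad \mathcal{L} = e^{\langle h,Z\rangle - |h|^2/2}, \quad \| \mathcal{L} - 1 \|_{L^2} \lesssim \eta.
\end{equation}

\begin{lemma}
\label{lem:Matrix}
The following hold with constants depending only on $d$.
\begin{itemize}
\item[(a)] $0 \leq M_r(Y|\cG) \leq I$. The matrix decreases if $\cG$ is enlarged, and it is unchanged if a $\cG$-measurable vector is added to $Y$.
\item[(b)] If $r_2/r_1$ is a positive integer, then $\tr \bM_{r_1}^{r_2}(Y|\cG) = H([Y]_{r_1} \,|\, [Y]_{r_2}, \cG) + O(1)$. Hence, for any $U$, the matrix $\bM_{r_1}^{r_2}(Y|\cG) - \bM_{r_1}^{r_2}(Y|\cG,U) \geq 0$ has trace
\begin{equation*}
I([Y]_{r_1}; U \,|\, [Y]_{r_2},\cG) + O(1).
\end{equation*}
\item[(c)] If $|Y-Y'| \leq \eta r$, then $M_r(Y|\cG) = M_r(Y'|\cG) + O(\eta)$. Hence a perturbation of $Y$ of size $O(r_1)$ changes $\bM_{r_1}^{r_2}$ by $O(1)$.
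\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear. For (b) let $\iota(r) = I(Y;Y+rZ\,|\,\cG)$. The identity of \cite{GSV} states that the derivative of $I(Y;\sqrt{\gamma}\,Y+Z)$ in $\gamma$ is half the least mean square error in estimating $Y$ from $\sqrt{\gamma}\,Y+Z$. In our notation, $-r \iota'(r) = \tr M_r(Y|\cG)$. Moreover,
\begin{equation*}
\iota(r) = H([Y]_r \,|\, \cG) - H([Y]_r \,|\, Y+rZ,\cG) + I(Y;Y+rZ \,|\, [Y]_r,\cG).
\end{equation*}
The last two terms are $O(1)$, because $\E|Y+rZ-[Y]_r|^2 \lesssim r^2$. This proves (b).

For (c) we may take $r=1$ and $\eta \leq 1$. Let $h=Y'-Y$ and $\widehat{Y}(w) = \E[Y \,|\, Y+Z=w,\cG]$. For a unit vector $v$, \eqref{eq:Shift} gives
\begin{equation*}
\langle M_1(Y'|\cG) v,v\rangle \leq \E \langle v, Y' - \widehat{Y}(Y'+Z)\rangle^2 = \E \big[ \langle v, h + Y - \widehat{Y}(Y+Z) \rangle^2 \mathcal{L} \big].
\end{equation*}
The vector $Y - \widehat{Y}(Y+Z) = \E[Z\,|\,Y+Z,\cG] - Z$ has bounded fourth moment. So the right-hand side equals $\langle M_1(Y|\cG) v,v\rangle + O(\eta)$. Now exchange $Y$ and $Y'$.
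\end{proof}

Suppose that knowing $\zeta$ reveals almost nothing about either $Y$ or $Y-\zeta$ at scale $r$. The next lemma shows that $Y$ is then locally uniform in the directions in which $\zeta$ fluctuates.

\begin{lemma}
\label{lem:Periods}
Let $\cG \subseteq \cF$ and $\cG \subseteq \cG^+$. Let $Y$ be $\cF$-measurable and $\zeta$ be $\cG^+$-measurable. Suppose that $\zeta'$ has the same conditional law given $\cF$ as $\zeta$, and that $|\zeta'-\zeta| \lesssim \eta r$ with $\eta \leq 1$. Put $\Gamma = \Cov(Z \,|\, Y+rZ,\cG)$ and
\begin{equation*}
\alpha = \tr \big( M_r(Y|\cG) - M_r(Y|\cG^+) \big) + \tr \big( M_r(Y-\zeta|\cG) - M_r(Y-\zeta|\cG^+) \big).
\end{equation*}
Then $r^{-1} \E |(I-\Gamma)(\zeta'-\zeta)| \lesssim \sqrt{\alpha} + \eta^2$.
\end{lemma}

\begin{proof}
Take $r=1$, $W=Y+Z$, and $h = \zeta'-\zeta$. For each value of $\cG$ define the smooth functions
\begin{equation*}
\phi(w) = \E[Z \,|\, W=w,\cG], \quad \psi(w) = \E[Z \,|\, W-\zeta=w,\cG].
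\end{equation*}
Both $\phi(W)$ and $\psi(W-\zeta)$ are orthogonal projections of $\E[Z\,|\,W,\cG^+]$. By Pythagoras' theorem, $\E|\phi(W) - \psi(W-\zeta)|^2 \leq 2\alpha$. The same holds with $\zeta'$, since $(W,\zeta',\cG)$ and $(W,\zeta,\cG)$ have the same law. By \eqref{eq:Shift} and the Cauchy--Schwarz inequality,
\begin{equation*}
\E |\phi(W+h) - \psi(W+h-\zeta')| \lesssim \sqrt{\alpha}.
\end{equation*}
As $W+h-\zeta' = W-\zeta$, we conclude that $\E|\phi(W+h)-\phi(W)| \lesssim \sqrt{\alpha}$.

Differentiating Bayes' formula gives $\nabla \phi(W) = I-\Gamma$. It also shows that the second derivatives of $\phi$ are, up to sign, centered third conditional moments of $Z$. Hence $\|\nabla^2 \phi(W)\|_{L^2} \lesssim 1$, and \eqref{eq:Shift} yields $\E|\nabla^2\phi(W+\lambda h)| \lesssim 1$ for $0 \leq \lambda \leq 1$. The claim follows from Taylor's formula.
\end{proof}

\section{Restriction estimates for quadratic manifolds and their cones}
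\label{section:Knapp}

In this section we take Theorem \ref{thm:Smooth} for granted.

\subsection{Proof of Theorem \ref{thm:Quadratic} and its corollaries}

\begin{lemma}
\label{lem:Descent}
Let $A_1,\ldots,A_l$ be linearly independent and $\gamma \in \R$. Suppose that $|\det g|^{\gamma} \lesssim (\det G(g))^{1/2}$ for all $g \in GL_d(\R)$ with $\|g\| \leq 1$. Then $\gamma \geq 2\kappa(Q)$.
\end{lemma}

\begin{proof}
Let $\Psi(g) = \frac12 \log\det G(g) - \gamma \log|\det g|$. Given $g$, let $\Pi$ be the projection onto a top eigenvector of $S(g) = \sum_j B_j^2$, and put $B_j(\tau) = e^{-\tau \Pi} B_j e^{-\tau \Pi}$. For $0\leq\tau\leq1$,
\begin{equation*}
\Psi(g e^{-\tau \Pi}) - \Psi(g) = \tfrac12 \log\det \big( \tr (B_i(\tau)B_j(\tau)) \big)_{i,j} + \gamma\tau = \tau (\gamma - 2\|S(g)\|) + O(\tau^2),
\end{equation*}
uniformly in $g$. If $\gamma<2\kappa(Q)$, a step of fixed small length $\tau$ lowers $\Psi$ by a fixed amount and does not increase $\|g\|$. Iterating from $g=I$ contradicts the assumed lower bound for $\Psi$.
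\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Quadratic} and Corollary \ref{cor:Cone}]
The Hessian of $\langle t,Q(\xi)\rangle/h$ in $(\xi,h)$ is the form
\begin{equation*}
(v,v_0) \mapsto h^{-1} \langle v - v_0\xi/h, A(t)(v - v_0 \xi/h) \rangle.
\end{equation*}
After a linear change of variables independent of $t$, it becomes $A(t) \oplus 0$. So $\kappa$ is at most $\kappa(Q)$ at each point of the cone, and both positive statements follow from Theorem \ref{thm:Smooth}.

If the $A_j$ are linearly dependent, the extensions are constant in some direction and no estimate with $p<\infty$ holds. Otherwise, let $\|g\| \leq 1$ and let $f$ be the indicator function of $gB_d(0,1)$. Then $|E_Qf| \gtrsim |\det g|$ on the set $\{ |g^t x| \leq c, \; \langle t, G(g)t\rangle \leq c\}$, which has measure $\sim |\det g|^{-1} (\det G(g))^{-1/2}$. Thus \eqref{eq:ST} implies the hypothesis of Lemma \ref{lem:Descent} with $\gamma = p/2-1$, and $p \geq 2+4\kappa(Q)$. For the cone take the same function, extended to be constant in $h$.
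\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Conjecture}]
The density in \cite{Gressman} is a power of the infimum over $SL_d(\R)$ of the norm of the affine curvature tensor. For $M_Q$ this tensor is
\begin{equation*}
\det(X_1,\ldots,X_d)\det\big(\langle Y_i,A_jY_i'\rangle\big)_{1\leq i,j\leq l}.
\end{equation*}
By the Cauchy--Binet formula, its norm after the action of $g$ is a constant multiple of $(\det G(g))^{1/2}$. This gives the criterion \eqref{eq:WellCurved}. By homogeneity, \eqref{eq:WellCurved} implies the hypothesis of Lemma \ref{lem:Descent} with $\gamma = 2l/d$. Hence $\kappa(Q) = l/d$, and Theorem \ref{thm:Quadratic} applies. The converse is part of \cite[Theorem~1.2]{CLMP}.
\end{proof}

\subsection{Examples}

For $l=1$ and $A_1$ of rank $k$ we find $\kappa=1/k$, in agreement with the classical exponent. For $Q=(\xi_1^2,\xi_1\xi_2)$, which is not well-curved, every $S(g)$ has eigenvalues $3/2$ and $1/2$, so the critical exponent is $8$.

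Suppose that the span of the linearly independent $A_j$ is invariant under a subgroup of $O(d)$ which acts irreducibly on $\R^d$. Then $S(I)$ is a multiple of the identity, and $\kappa = l/d$. This covers the complex parabola, the space of all quadratic forms, and the space of harmonic ones. It also covers $Q(\omega) = \omega \wedge \omega$ on $\Lambda^2\R^5$, where $(d,l) = (10,5)$ and the critical exponent is $4$. In this example $A(t)$ has rank $6$ for every $t \neq 0$, so the determinant in the Christ--Mockenhaupt condition vanishes identically.

\section{Restriction estimates for smooth manifolds}
\label{section:Proof}

We now prove Theorem \ref{thm:Smooth}. Choose $\kappa_0$ larger than the supremum in the theorem such that $p_0 = 2+4\kappa_0<p$. By compactness it suffices to work near one point. After a translation, and linear changes of variables in $\xi$ and in $t$, we may assume the following. The map $\Phi$ belongs to $C_c^\infty(\R^d;\R^l)$, and on an open ball $U \subseteq (0,1)^d$ the matrices $A_\xi(e) = \partial^2 \langle e,\Phi\rangle(\xi)$ satisfy
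\begin{equation}
\label{eq:Normalization}
\tr \big(A_\xi(e)^2\big) \geq |e|^2 \quad (e \in \R^l), \qquad \sum_{j=1}^l \big(\partial^2\Phi_j(\xi)\big)^2 \leq \kappa_0 I.
\end{equation}
From now on $E$ acts on functions supported in $U$. The main estimate concerns level sets.

\begin{proposition}
\label{prop:LevelSet}
Let $\|f\|_{L^2} \leq 1$, $\lambda>0$, and $R \geq 2$. Let $X$ be the set of $z \in \Z^n \cap [0,R)^n$ such that $|Ef| \geq \lambda$ somewhere on $z+[0,1]^n$. Then $\#X \lesssim_\varepsilon R^\varepsilon \lambda^{-p_0}$ for every $\varepsilon>0$.
\end{proposition}

\begin{proof}[Proof of (Proposition \ref{prop:LevelSet} $\Rightarrow$ Theorem \ref{thm:Smooth})]
Summation over dyadic $\lambda$ with $R^{-n} \leq \lambda \lesssim 1$ gives $\|Ef\|_{L^{p_0}(B)} \lesssim_\varepsilon R^\varepsilon \|f\|_{L^2}$ for every ball $B$ of radius $R$. Let $\chi \in C_c^\infty(U)$ be real and $\mathcal{K} = E(\chi^2)$. By the $TT^*$ argument it suffices to bound convolution with $\mathcal{K}$ from $L^{p'}$ to $L^p$.

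Decompose $\mathcal{K}$ into a compactly supported piece and smooth dyadic pieces $\mathcal{K}_R = \mathcal{K}\psi(\cdot/R)$. The first piece is harmless. Localizing to balls of radius $R$ and writing $\psi$ as a Fourier integral, we obtain $\|\mathcal{K}_R * F\|_{L^{p_0}} \lesssim_\varepsilon R^{2\varepsilon} \|F\|_{L^{p_0'}}$. By \eqref{eq:Normalization} the graph has finite type two, so $\|\mathcal{K}_R\|_{L^\infty} \lesssim R^{-1/2}$; see \cite[Chapter~VIII, Theorem~2]{Stein}. For small $\varepsilon$, interpolation gives a summable bound from $L^{p'}$ to $L^p$.
\end{proof}

We turn to Proposition \ref{prop:LevelSet} and assume $X \neq \emptyset$. Given $\varepsilon$, choose a large integer $D$, then an integer $N$ which is large in terms of $D$. Let $K$ be a large multiple of $N$. It suffices to consider $R=D^K$. Put
\begin{equation*}
L = \log R, \quad r_k = D^k, \quad \Lambda = R^{1/N}.
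\end{equation*}
Implicit constants depend only on $\Phi$ and $\kappa_0$ unless indicated. The symbol $o(\cdot)$ refers to $K \to \infty$ with $D,N$ fixed, uniformly in $f$ and $\lambda$. At the cost of a power of $L$, we may assume that $\supp f$ has diameter at most $1/L$. We fix $\xi_* \in \supp f$ and write $A(e) = A_{\xi_*}(e)$.

The argument has three parts:
\begin{itemize}
\item We attach a random frequency $\xi$ to a random point $(x,t) \in X$. The entropy of $(x,t)$ is bounded by a quantity $\cB \leq \log \lambda^{-2} + O(\varepsilon L)$, plus the entropy of the times at which a wave packet meets $X$.
\item We construct a matrix $\bP \geq 0$ with $\tr \bP \leq \cB + O(\varepsilon L)$. It records the directions in which the position is spread out or the frequency is concentrated.
\item We show that a wave packet can return to $X$ after a time $\rho e$, $|e|=1$, essentially only if $2\tr(A(e)^2\bP) \geq \log\rho$. By \eqref{eq:Normalization}, the entropy of the times is then at most $2\kappa_0\tr\bP+O(\varepsilon L)$.
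\end{itemize}

\subsection{A random wave packet}

Let $w_r(x) = (1+|x|/r)^{-2d}$. For a cube $\theta = \xi_\theta+[0,1/r)^d$ with $r\geq1$ define
\begin{equation*}
u_\theta = E(f1_\theta), \quad F_\theta(x,t) = \int |u_\theta(x',t)|^2 w_r(x-x')\,dx'.
\end{equation*}
For $|t-t'| \lesssim r^2$, the propagator from time $t'$ to time $t$ at frequencies in $\theta$ has a kernel bounded by $Cr^{-d}(1+|x+\nabla\langle t-t',\Phi\rangle(\xi_\theta)|/r)^{-10d}$. Consequently,
\begin{equation}
\label{eq:Propagation}
F_\theta(x,t) \sim F_\theta(x',t') \quad \text{if } |t-t'| \lesssim r^2, \; |x-x'+\nabla\langle t-t',\Phi\rangle(\xi_\theta)| \lesssim r.
\end{equation}

Choose $(x,t) \in X$ uniformly at random. We construct random nested cubes $\theta_k = \xi^k + [0,1/r_k)^d$ for $0 \leq k \leq K$, starting from $\xi^0=0$. Once $\theta_k$ is chosen, set
\begin{gather*}
t^k = [t]_{r_k^2}, \qquad y^k = x + \nabla\langle t-t^k,\Phi\rangle(\xi^k), \\
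T_k = (t^k,\xi^k,[y^k]_{r_k}), \qquad \widetilde{T}_k = (t^k,\xi^k,[y^k]_{r_{k+1}}).
\end{gather*}
Thus $T_k$ is a wave packet of width $r_k$ and length $r_k^2$ through $(x,t)$. For the $D^d$ subcubes $\theta' \subseteq \theta_k$ of side $1/r_{k+1}$ put
\begin{equation*}
G_k = \sum_{\theta'} F_{\theta'}([y^k]_{r_{k+1}},t^k), \qquad p_k(\theta') = G_k^{-1} F_{\theta'}([y^k]_{r_{k+1}},t^k),
\end{equation*}
and choose $\theta_{k+1}$ with law $p_k$. Here $G_k>0$, since inductively $f1_{\theta_k} \neq 0$. Finally, let $\xi=\xi^K$ and let $\pi_0$ be the law of $(x,t,\xi)$. Note that $\xi^k = [\xi]_{1/r_k}$ and $\pi_0(\xi\,|\,x,t) = \prod_{k<K} p_k(\theta_{k+1})$.

Call $\theta'$ \emph{heavy} if $p_k(\theta') \geq D^{-2d}$, and let $\mathcal{H}_k \subseteq \Z^d$ consist of the points $r_{k+1}\xi_{\theta'}$ with $\theta'$ heavy. Consider the John ellipsoid of the convex hull of $\mathcal{H}_k-\mathcal{H}_k$, taken in its linear span. Let $V_k$ be the span of its semi-axes of length at least $\log D$. Write $\Pi_k$ and $\Pi_k^\perp$ for the projections onto $V_k$ and $V_k^\perp$, and $m_k = \dim V_k^\perp$. Then
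\begin{equation}
\label{eq:John}
\max_{c,c' \in \mathcal{H}_k} |\Pi_k^\perp(c-c')| \lesssim \log D, \qquad |\Pi_k \nu| \log D \leq \max_{c,c' \in \mathcal{H}_k} \langle \nu, c-c'\rangle \quad (\nu \in \R^d).
\end{equation}
The objects $G_k$, $p_k$, $\mathcal{H}_k$, $V_k$ are functions of $\widetilde{T}_k$. The uncertainty principle enters through the following lemma.

\begin{lemma}
\label{lem:Uncertainty}
There is a probability distribution $\varpi_k$ on $r_k\Z^d$, depending only on $\widetilde{T}_k$, such that
\begin{equation*}
p_k(\theta_{k+1}) F_{\theta_k}(x,t) \lesssim (\log D)^d D^{-m_k} \, \varpi_k([\Pi_k y^k]_{r_k}) \, F_{\theta_{k+1}}(x,t).
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\widetilde{T}_k$ and let $x_0 = [y^k]_{r_{k+1}}$, $q = x_0+[0,r_{k+1})^d$. By \eqref{eq:Propagation} we have $F_{\theta_k}(x,t) \sim F_{\theta_k}(y^k,t^k)$ and $p_k(\theta_{k+1})G_k \sim F_{\theta_{k+1}}(x,t)$. So it suffices to prove
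\begin{equation}
\label{eq:Bernstein}
\sum_{c} \sup \big\{ F_{\theta_k}(y,t^k) : y \in q, \; [\Pi_ky]_{r_k} = c \big\} \lesssim (\log D)^d D^{-m_k} G_k,
\end{equation}
where $c$ runs over the $O(D^{d-m_k})$ values which occur.

Split $u_{\theta_k}(\cdot,t^k) = v+v'$, where $v$ is the sum over the heavy cubes. The weight $w = w_{r_{k+1}}(\cdot-x_0)$ is comparable to one with Fourier support in $B_d(0,1/r_{k+1})$. By orthogonality,
\begin{equation*}
\int |v|^2w \lesssim G_k, \qquad \int |v'|^2w \lesssim D^{-d}G_k.
\end{equation*}
For $y \in q$ we have $w_{r_k}(y-\cdot) \lesssim w$ everywhere, and $w_{r_k}(y-\cdot) \lesssim D^{-d}w$ outside $B = B_d(x_0,2dr_{k+1})$. Hence $v'$ and $v1_{B^c}$ contribute $O(D^{-d}G_k)$ to each term of \eqref{eq:Bernstein}, which is acceptable.

Let $\psi$ be a Schwartz function adapted to $B$, with $|\psi| \geq 1$ on $B$ and Fourier support in $B_d(0,1/r_{k+1})$. Write points as $(z',z'') \in V_k \times V_k^\perp$ and let $\varrho(z') = \int |\psi v|^2 dz''$, so that $\int\varrho \lesssim G_k$. By \eqref{eq:John} and Bernstein's inequality in $z''$,
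\begin{equation*}
|\psi v|^2(z',z'') \lesssim (\log D/r_{k+1})^{m_k}\varrho(z').
\end{equation*}
Integration in $z''$ gives
\begin{equation*}
\int_B |v|^2 w_{r_k}(y-\cdot) \lesssim \Big(\frac{\log D}{D}\Big)^{m_k} \int_{V_k} \varrho(z') \Big(1+\frac{|\Pi_ky-z'|}{r_k}\Big)^{m_k-2d} dz'.
\end{equation*}
Since $2d-m_k>\dim V_k$, we can sum over $c$ and obtain \eqref{eq:Bernstein}.
\end{proof}

We also need the coarser scales $\Lambda^a$, which we mark by subscripts:
\begin{equation*}
t_s = [t]_{\Lambda^s}, \quad \xi_b = [\xi]_{\Lambda^{-b}}, \quad y_s = x+\nabla\langle t-t_s,\Phi\rangle(\xi), \quad \bM_a = \bM_{\Lambda^a}^{\Lambda^{a+1}}.
\end{equation*}
Observe that
\begin{equation}
\label{eq:Transport}
y_{s+1} = y_s + \nabla\langle t_s-t_{s+1},\Phi\rangle(\xi_b) + O(\Lambda^{s+1-b}).
\end{equation}
All variables introduced so far are fixed functions of $(x,t,\xi)$. For any law $\pi \ll \pi_0$ and $0 \leq b \leq a<N$ we can therefore define
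\begin{equation*}
\bM^\pi(a,b) = \bM_a(y_{a+b} \,|\, \xi_b,t_{a+b}), \qquad \bV^\pi(a) = \log D \sum_{k:\,\Lambda^a \leq r_k<\Lambda^{a+1}} \E\, \Pi_k^\perp,
\end{equation*}
with the right-hand sides computed under $\pi$. We pass to a law for which these matrices are stable under conditioning.

\begin{lemma}
\label{lem:Stable}
There is a law $\pi \leq e^{o(L)}\pi_0$ with the following property. For every fixed $c>0$ and every law $\pi' \leq \pi/c$,
\begin{equation*}
\bM^{\pi'}(a,b) = \bM^\pi(a,b) + o(L), \qquad \bV^{\pi'}(a) = \bV^\pi(a)+o(L).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathbf{v}(\pi)$ be the vector of all entries of these matrices, divided by $L$. Its Euclidean norm is $O(1)$. Let $\beta(\pi) = \log\max(\pi/\pi_0)$, and choose $\pi$ which maximizes $|\mathbf{v}(\pi)|^2 - L^{-1/2}\beta(\pi)$ up to an error $L^{-1/2}$. Comparison with $\pi_0$ gives $\beta(\pi) \lesssim L^{1/2}$.

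Write $\pi = \frac c2\pi'+(1-\frac c2)\pi''$, so that $\pi'' \leq 2\pi$. By the choice of $\pi$, both $|\mathbf{v}(\pi')|^2$ and $|\mathbf{v}(\pi'')|^2$ are at most $|\mathbf{v}(\pi)|^2+o(1)$. Lemma \ref{lem:Matrix}(b), with $U$ the label of the mixture, shows that
\begin{equation*}
\mathbf{v}(\pi) = \tfrac c2\mathbf{v}(\pi')+(1-\tfrac c2)\mathbf{v}(\pi'')+o(1).
\end{equation*}
Expanding the square gives $\mathbf{v}(\pi') = \mathbf{v}(\pi)+o(1)$.
\end{proof}

From now on $(x,t,\xi)$ has the law $\pi$, and we drop the superscript $\pi$. Since $\pi \leq e^{o(L)}\pi_0$, the chain rule for relative entropy gives
\begin{equation}
\label{eq:Tilt}
H(x,t) \geq \log\#X - o(L), \qquad \E\log\frac{1}{\pi_0(\xi\,|\,x,t)} \leq H(\xi\,|\,x,t)+o(L).
\end{equation}
Define
\begin{equation*}
c_k = \E[m_k]\log D + H([\Pi_ky^k]_{r_k} \,|\, \widetilde{T}_k), \qquad \cB = \sum_{k<K}c_k + I(\xi;x,t).
\end{equation*}

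\begin{lemma}
\label{lem:Budget}
We have
\begin{align}
\label{eq:BudgetI}
\cB &\leq \log\lambda^{-2} + O(K\log\log D) + o(L), \\
\label{eq:BudgetII}
H(x,t) &\leq \cB + \sum_{k<K} H(t^k\,|\,T_{k+1}) + O(K).
\end{align}
\end{lemma}

\begin{proof}
Bernstein's inequality and \eqref{eq:Propagation} give $\lambda^2 \lesssim F_{\theta_0}(x,t)$, and Plancherel's theorem gives $F_{\theta_K}(x,t) \lesssim \|f1_{\theta_K}\|_{L^2}^2$. Multiplying the inequalities of Lemma \ref{lem:Uncertainty}, we find
\begin{equation*}
\lambda^2\pi_0(\xi\,|\,x,t) \leq (C\log D)^{dK} \|f1_{\theta_K}\|_{L^2}^2 \prod_{k<K} D^{-m_k}\varpi_k([\Pi_ky^k]_{r_k}).
\end{equation*}
Take logarithms and expectations. By Gibbs' inequality,
\begin{equation*}
-\E\log\|f1_{\theta_K}\|_{L^2}^2 \geq H(\xi), \qquad -\E\log\varpi_k([\Pi_ky^k]_{r_k}) \geq H([\Pi_ky^k]_{r_k}\,|\,\widetilde{T}_k).
\end{equation*}
Together with \eqref{eq:Tilt} this yields \eqref{eq:BudgetI}.

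Next, $H(T_k) \leq H(\widetilde{T}_k)+c_k+O(1)$. Because
\begin{equation*}
y^{k+1} = y^k+\nabla\langle t^k-t^{k+1},\Phi\rangle(\xi^{k+1})+O(r_k),
\end{equation*}
the pair $(\widetilde{T}_k,\xi^{k+1})$ takes $O(1)$ values given $(T_{k+1},t^k)$. Also, $\widetilde{T}_k$ is a function of $(\xi^k,x,t)$. Therefore
\begin{equation*}
H(\widetilde{T}_k) + H(\xi^{k+1}\,|\,\xi^k,x,t) \leq H(\widetilde{T}_k,\xi^{k+1}) \leq H(T_{k+1})+H(t^k\,|\,T_{k+1})+O(1).
\end{equation*}
Summing over $k$ gives \eqref{eq:BudgetII}, as $H(T_0) = H(x,t)$ and $H(T_K) = H(\xi)+O(1)$.
\end{proof}

\subsection{A matrix which controls all scales}

For $0 \leq a,b<N$ and $j=1,2$ let
\begin{equation*}
\Delta_j(a,b) = I\big([y_{a+b}]_{\Lambda^a} ; \xi_{b+j} \,\big|\, [y_{a+b}]_{\Lambda^{a+1}},\xi_b,t_{a+b}\big).
\end{equation*}
This measures the dependence between one scale of the position and one scale of the frequency.

\begin{lemma}
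\label{lem:Delta}
We have $\sum_{a,b}\Delta_1(a,b) \leq I(\xi;x,t)+O(N^2)$ and $\sum_{a,b}\Delta_2(a,b) \leq 2dL+O(N^2)$.
\end{lemma}

\begin{proof}
Fix $b$ and let $U_a = ([y_{a+b}]_{\Lambda^a},\xi_b,t_{a+b})$. By \eqref{eq:Transport}, $U_{a+1}$ takes $O(1)$ values given the conditioning in $\Delta_j(a,b)$. Hence
\begin{equation*}
\Delta_j(a,b) \leq H(\xi_{b+j}\,|\,U_{a+1}) - H(\xi_{b+j}\,|\,U_a)+O(1).
\end{equation*}
Since $U_0$ takes $O(1)$ values given $(\xi_b,x,t)$, we obtain
\begin{equation*}
\sum_a\Delta_j(a,b) \leq H(\xi_{b+j}\,|\,\xi_b) - H(\xi_{b+j}\,|\,\xi_b,x,t)+O(N).
\end{equation*}
Now sum over $b$. For $j=1$ use the chain rule, and for $j=2$ use $H(\xi_{b+2}|\xi_b) \leq 2d\log\Lambda$.
\end{proof}

\begin{proposition}
\label{prop:Matrix}
There are matrices $\bP_a \geq 0$, $0 \leq a<N$, with
\begin{equation*}
\bV(a) \leq \bP_a, \qquad \bM(a,b) \leq \bP_a+O(N) \quad (0 \leq b \leq a),
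\end{equation*}
such that $\bP = \sum_a\bP_a$ satisfies $\tr\bP \leq \cB+O(K+N^2)$.
\end{proposition}

\begin{proof}
Abbreviate $\bM^k = \bM_{r_k}^{r_{k+1}}$ and define
\begin{equation*}
\bC_k = \log D\;\E\,\Pi_k^\perp + \bM^k(\Pi_ky^k\,|\,\widetilde{T}_k) + \big[\bM^k(y^k\,|\,t^k,\xi^k) - \bM^k(y^k\,|\,\widetilde{T}_k)\big].
\end{equation*}
By Lemma \ref{lem:Matrix}, the bracket is positive semidefinite with trace $O(1)$, and $\tr\bC_k \leq c_k+O(1)$. Estimating $Z$ from $\Pi_k(y^k+rZ)$ and $\widetilde{T}_k$ alone shows that
\begin{equation*}
M_r(y^k\,|\,\widetilde{T}_k) \leq \E\,\Pi_k^\perp+M_r(\Pi_ky^k\,|\,\widetilde{T}_k).
\end{equation*}
So $\bC_k$ dominates both $\log D\;\E\,\Pi_k^\perp$ and $\bM^k(y^k\,|\,t^k,\xi^k)$.

Let $\bC(a)$ be the sum of the $\bC_k$ with $\Lambda^a \leq r_k<\Lambda^{a+1}$. Then $\bV(a) \leq \bC(a)$. For these $k$, the pair $(\xi_{a+1},t_{2a})$ determines $(t^k,\xi^k)$, and it determines $y_{2a}-y^k$ up to $O(\Lambda^a)$. By Lemma \ref{lem:Matrix}(a) and (c),
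\begin{equation}
\label{eq:Planck}
\bM_a(y_{2a}\,|\,\xi_{a+1},t_{2a}) \leq \bC(a)+O(1).
\end{equation}

Next put $\bD(a,b) = \bM(a,b) - \bM_a(y_{a+b}\,|\,\xi_{b+1},t_{a+b})$. This matrix is positive semidefinite with trace $\Delta_1(a,b)+O(1)$. For $b<a$, \eqref{eq:Transport} and Lemma \ref{lem:Matrix} give
\begin{equation*}
\bM(a,b) - \bD(a,b) = \bM_a(y_{a+b+1}\,|\,\xi_{b+1},t_{a+b})+O(1) \leq \bM(a,b+1)+O(1).
\end{equation*}
For $b=a$ the left-hand side is bounded by \eqref{eq:Planck}. Hence $\bP_a = \bC(a)+\sum_{b \leq a}\bD(a,b)$ satisfies the two inequalities. The trace bound follows from Lemma \ref{lem:Delta}.
\end{proof}

\subsection{Return times of wave packets}

Define a nonnegative quadratic form on $\R^l$ by
\begin{equation*}
\mathfrak{q}(e) = 2\tr(A(e)^2\bP).
\end{equation*}
By \eqref{eq:Normalization}, its eigenvalues $\mu_1,\ldots,\mu_l$ satisfy
\begin{equation}
\label{eq:Trace}
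\mu_1+\ldots+\mu_l \leq 2\kappa_0\tr\bP.
\end{equation}
Call an integer $s$ \emph{regular} if $3 \leq s \leq N-2$ and $\sum_{a+b=s}\Delta_2(a,b) \leq L/\sqrt{N}$. By Lemma \ref{lem:Delta}, only $O(\sqrt{N})$ integers in $[-1,N]$ are not regular.

\begin{proposition}
\label{prop:Return}
Suppose that $\rho = r_{k+1}^2$ satisfies $\Lambda^{s+1} \leq \rho<\Lambda^{s+2}$ with $s$ regular. Let $w = \#\{i : \mu_i \geq \log\rho-\varepsilon L\}$. Then
\begin{equation*}
H(t^k\,|\,T_{k+1}) \leq 2w\log D+O(1).
\end{equation*}
\end{proposition}

\begin{proof}
Given $T_{k+1}$, the variable $t^k$ takes at most $D^{2l}$ values, so we may assume $w<l$. Call a value popular if its conditional probability is at least $D^{-3l}$. Call $T_{k+1}$ \emph{broad} if it has more than $C_0D^{2w}$ popular values, where $C_0=C_0(l)$ is large. The unpopular values have total probability at most $D^{-l}$. Hence
\begin{equation*}
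H(t^k\,|\,T_{k+1}) \leq 2w\log D+O(1)+2l\log D\cdot\PP(T_{k+1}\text{ is broad}).
\end{equation*}
We assume that the last probability is at least $1/\log D$ and derive a contradiction.

\smallskip

\emph{Step 1: Several points on one wave packet.} Let $(x^{(i)},t^{(i)},\xi^{(i)})$, $0 \leq i \leq w+1$, be copies of $(x,t,\xi)$ which share $T_{k+1}$ and are conditionally independent given $T_{k+1}$. We identify the copy $i=0$ with $(x,t,\xi)$. Put
\begin{equation*}
\tau = (t_s^{(0)},\ldots,t_s^{(w+1)}), \qquad v_i = t_s^{(i)}-t_s^{(0)}.
\end{equation*}
Then $|v_i| \lesssim \rho$, and $H(\tau\,|\,t_s^{(i)}) \lesssim \log\Lambda = L/N$ for each $i$.

Let $T_{k+1}$ be broad. Choose popular values $z_0,\ldots,z_{w+1}$ successively, each as far as possible from the affine span of its predecessors. The distances $h_1 \geq \ldots \geq h_{w+1}$ exceed a large multiple of $r_k^2$. Indeed, otherwise all popular values would be close to a $w$-dimensional plane, and there would be fewer than $C_0D^{2w}$ of them. In the Gram--Schmidt basis, the matrix with columns $z_i-z_0$ is $\mathrm{diag}(h_i)$ times a unipotent triangular matrix with entries in $[-1,1]$. So its least singular value is $\gtrsim h_{w+1}$.

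With conditional probability at least $D^{-3l(l+1)}$ we have $t_s^{(i)} \in z_i+[0,r_k^2)^l$ for all $i$. It follows that, with probability $\gtrsim_D1$, the least singular value of $(v_1,\ldots,v_{w+1})$ is at least $r_k^2 = \rho/D^2$. In this case the span of the $v_i$ contains a unit vector $e=e(\tau)$ in the $(l-w)$-dimensional space spanned by the eigenvectors with $\mu_i<\log\rho-\varepsilon L$. By pigeonholing, there are a fixed unit vector $e_0$ with
\begin{equation}
\label{eq:Contradiction}
\mathfrak{q}(e_0)<\log\rho-\varepsilon L
\end{equation}
and a $\tau$-measurable event $\cE$ with $\PP(\cE) \gtrsim_D 1$, on which
\begin{equation}
\label{eq:Event}
|e-e_0| \leq \frac{1}{\log D}, \qquad e = \sum_i \gamma_i\frac{v_i}{\rho} \quad \text{with } |\gamma_i| \leq D^2.
\end{equation}

\smallskip

\emph{Step 2: Position and frequency are almost independent at each of these times.} Let $b_0 = \lfloor(s-3)/2\rfloor$. For $0 \leq b \leq b_0$ and $a=s-b$ we have $\Lambda^{b+2} \leq r_{k+1} \leq \Lambda^a$. In particular, all copies share $\xi_{b+2}$. Set
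\begin{gather*}
Y = x+\nabla\langle t-t_s,\Phi\rangle(\xi_b), \qquad \zeta_i = \nabla\langle v_i,\Phi\rangle(\xi_{b+2}), \\
\cG = (\xi_b,\tau), \qquad \cG^+ = (\xi_{b+2},\tau).
\end{gather*}
Note that $\zeta_0=0$. Since the copies share $T_{k+1}$ and $\rho\Lambda^{-b-2} \leq \Lambda^a$, we have
\begin{equation*}
Y-\zeta_i = y_s^{(i)}+O(\Lambda^a).
\end{equation*}
For $\Lambda^a \leq r<\Lambda^{a+1}$ let
\begin{equation*}
\alpha(r) = \sum_{i=0}^{w+1}\tr\big(M_r(Y-\zeta_i\,|\,\cG) - M_r(Y-\zeta_i\,|\,\cG^+)\big).
\end{equation*}
By Lemma \ref{lem:Matrix}, the integral of the $i$th summand over this range with respect to $dr/r$ is at most
\begin{equation*}
\begin{split}
&\tr\big(\bM_a(y_s^{(i)}\,|\,\xi_b,t_s^{(i)}) - \bM_a(y_s^{(i)}\,|\,\xi_{b+2},\tau)\big)+O(1) \\
&\quad = \Delta_2(a,b)+I\big([y_s^{(i)}]_{\Lambda^a};\tau\,\big|\,[y_s^{(i)}]_{\Lambda^{a+1}},\xi_{b+2},t_s^{(i)}\big)+O(1).
\end{split}
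\end{equation*}
With $U'_a = ([y_s^{(i)}]_{\Lambda^a},\xi_{s-a+2},t_s^{(i)})$, the last mutual information is at most $H(\tau|U'_{a+1})-H(\tau|U'_a)$. These differences telescope, and their sum is at most $H(\tau|t_s^{(i)}) \lesssim L/N$. As $s$ is regular,
\begin{equation}
\label{eq:Alpha}
\int_{\Lambda^{s-b_0}}^{\Lambda^{s+1}}\alpha(r)\frac{dr}{r} \lesssim \frac{L}{\sqrt{N}}.
\end{equation}

Let $\eta=N^{-1/8}$, and let $J$ be the union of the intervals $[D^2\eta^{-1}\Lambda^a,\Lambda^{a+1})$ over $s-b_0 \leq a \leq s$. Then
\begin{equation}
\label{eq:LengthJ}
\int_J\frac{dr}{r} = \frac12\log\rho+O(L/N).
\end{equation}
For $r \in J$, with $a$ and $b$ as above, define $j=j(r)$ by $r_{j-1}<\rho/(\eta r) \leq r_j$. The definition of $J$ ensures that
\begin{equation*}
\Lambda^b \leq r_j<r_{j+1} \leq \Lambda^{b+2}.
\end{equation*}
Therefore $Y$, $\cG$, and $\widetilde{T}_j$ are measurable with respect to $\cF_j = (x,t,\xi^j,\tau)$.

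Let $\xi'$ be a conditionally independent copy of $\xi$ given $\cF_j$. Define $\zeta_i'$ like $\zeta_i$, with $\xi'$ in place of $\xi$, and put $\omega = r_{j+1}(\xi'_{b+2}-\xi_{b+2})$. We have $|\zeta_i'-\zeta_i| \lesssim \rho/r_j \leq \eta r$. Since $\xi_{b+2}$ and $\xi'_{b+2}$ are within $O(1/L)$ of $\xi_*$,
\begin{equation*}
\frac{\zeta_i'-\zeta_i}{r} = \frac{\rho}{rr_{j+1}}\big(A(v_i/\rho)\omega+o(1)\big), \qquad \frac{\rho}{rr_{j+1}} \geq \frac{\eta}{D^2}.
\end{equation*}
The matrix $\Gamma_r = \Cov(Z\,|\,Y+rZ,\cG)$ does not depend on $i$. Applying Lemma \ref{lem:Periods} for each $i$ and then using \eqref{eq:Event}, we obtain
\begin{equation}
\label{eq:Periods}
\E\big[1_\cE\,|(I-\Gamma_r)A(e)\omega|\big] \lesssim_D \eta^{-1}\sqrt{\alpha(r)}+\eta.
\end{equation}

\smallskip

\emph{Step 3: The fluctuations $\omega$ span $V_j$.} Let $\mathcal{N}_j \in \cF_j$ be the event that some heavy cube $\theta'\subseteq\theta_j$ has $\PP(\theta_{j+1}=\theta'\,|\,\cF_j)<D^{-2d}/2$. Consider the expected relative entropy of this conditional law with respect to $p_j$. By the chain rule and \eqref{eq:Tilt}, its sum over all $j<K$ equals
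\begin{equation*}
\E\log\frac{1}{\pi_0(\xi\,|\,x,t)} - H(\xi\,|\,x,t,\tau) \leq H(\tau\,|\,t_s)+o(L) \lesssim L/N.
\end{equation*}
Pinsker's inequality yields
\begin{equation}
\label{eq:Pinsker}
\sum_{j<K}\PP(\mathcal{N}_j) \lesssim_D L/N.
\end{equation}
Outside $\mathcal{N}_j$, for any $c,c' \in \mathcal{H}_j$ we have $\omega = c-c'+O(1)$ with conditional probability at least $D^{-4d}/4$. So \eqref{eq:John} gives, for every $\nu \in \R^d$,
\begin{equation*}
|\Pi_j\nu| \leq C_D\,\E\big[|\langle\nu,\omega\rangle|\,\big|\,\cF_j\big]+\frac{C|\nu|}{\log D}.
\end{equation*}
We apply this to the columns of $A(e)(I-\Gamma_r)$. This is legitimate because they are functions of $\cF_j$ and the independent vector $Z$. Note that $\E[\tr\Gamma_r\,|\,\cE] \leq d$, because $\cE$ is $\cG$-measurable, and that $\E\|\Gamma_r\|^2 \lesssim 1$. By \eqref{eq:Periods}, and the Cauchy--Schwarz inequality on $\mathcal{N}_j$,
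\begin{equation}
\label{eq:Saturation}
\E\big[\|\Pi_jA(e)(I-\Gamma_r)\|\,\big|\,\cE\big] \leq \frac{C}{\log D}+C_D\,\sigma(r),
\end{equation}
where $\sigma(r) = \eta^{-1}\sqrt{\alpha(r)}+\eta+\PP(\mathcal{N}_{j(r)})^{1/2}$. Each value of $j(r)$ is taken on a set of logarithmic measure at most $\log D$. So \eqref{eq:Alpha}, \eqref{eq:Pinsker}, and the Cauchy--Schwarz inequality give
\begin{equation}
\label{eq:Error}
\int_J\sigma(r)\frac{dr}{r} \lesssim_D N^{-1/8}L.
\end{equation}

\smallskip

\emph{Step 4: Summation over the scales.} Write $A=A(e)$. Since $A\Gamma_rA \geq 0$, \eqref{eq:Normalization} shows that on $\cE$
\begin{equation*}
\begin{split}
1 \leq \tr A^2 &= \tr(A^2\Pi_j^\perp)+\tr(\Pi_jA\Gamma_rA)+\tr(\Pi_jA(I-\Gamma_r)A) \\
&\leq \tr\big(A^2(\Pi_j^\perp+\Gamma_r)\big)+C\|\Pi_jA(I-\Gamma_r)\|.
\end{split}
\end{equation*}
Take the expectation given $\cE$, replace $e$ by $e_0$ in the main term, and integrate over $J$. By \eqref{eq:Event}, \eqref{eq:LengthJ}, \eqref{eq:Saturation}, and \eqref{eq:Error},
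\begin{equation}
\label{eq:Summed}
\frac12\log\rho \leq \tr\Big(A(e_0)^2\int_J\E\big[\Pi_{j(r)}^\perp+\Gamma_r\,\big|\,\cE\big]\frac{dr}{r}\Big)+\frac{CL}{\log D}+C_DN^{-1/8}L.
\end{equation}

Let $\pi' \leq \pi/\PP(\cE)$ be the law of $(x,t,\xi)$ given $\cE$. As $\cE$ is $\cG$-measurable, $\E[\Gamma_r|\cE]$ is the matrix $M_r(Y|\cG)$ for the conditioned probability. By Lemma \ref{lem:Matrix}(a), it is at most $M_r(Y\,|\,\xi_b,t_s)$ computed under $\pi'$. Recall that $Y=y_s+O(\Lambda^a)$ and $r_{j(r)}<\Lambda^{b_0+2}$. Hence the integral in \eqref{eq:Summed} is at most
\begin{equation*}
\sum_{a=0}^{b_0+1}\bV^{\pi'}(a)+\sum_{a=s-b_0}^{s}\bM^{\pi'}(a,s-a)+O(N).
\end{equation*}
The two ranges of $a$ are disjoint. By Lemma \ref{lem:Stable} and Proposition \ref{prop:Matrix}, this is at most $\bP+o(L)$. We arrive at
\begin{equation*}
\log\rho \leq \mathfrak{q}(e_0)+\Big(\frac{C}{\log D}+C_DN^{-1/8}+o(1)\Big)L.
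\end{equation*}
This contradicts \eqref{eq:Contradiction} if $D$, then $N$, and then $K$ are large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LevelSet}]
If $r_k^2 \geq R$, then $t^k=0$. For the other $k$ which are not covered by Proposition \ref{prop:Return} we use $H(t^k|T_{k+1}) \leq 2l\log D$. They belong to $O(\sqrt{N})$ values of $s$ and contribute $O(L/\sqrt{N})$ in total. Each eigenvalue $\mu_i$ is counted in $w$ for at most $(\mu_i+\varepsilon L)/(2\log D)$ values of $k$. By \eqref{eq:Trace} and Proposition \ref{prop:Matrix},
\begin{equation*}
\sum_{k<K}H(t^k\,|\,T_{k+1}) \leq \sum_{i=1}^l(\mu_i+\varepsilon L)+O(K+L/\sqrt{N}) \leq 2\kappa_0\cB+O(\varepsilon L).
\end{equation*}
Here we used that $K=L/\log D$, so that even $K\log\log D \leq \varepsilon L$. Now \eqref{eq:Tilt} and Lemma \ref{lem:Budget} give
\begin{equation*}
\log\#X \leq (1+2\kappa_0)\log\lambda^{-2}+O(\varepsilon L).
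\end{equation*}
Since $2(1+2\kappa_0)=p_0$ and $\varepsilon$ was arbitrary, the proposition follows.
\end{proof}

\section{Square function and local smoothing estimates}
\label{section:Applications}

Both parts of Theorem \ref{thm:Applications} follow from Theorem \ref{thm:Quadratic} by standard localization arguments. For the second part we follow Rogers \cite{Rogers}. By Galilean invariance, \eqref{eq:ST} holds uniformly for frequencies in any ball of bounded radius.

\begin{proof}[Proof of Theorem \ref{thm:Applications}(i)]
Let $r=\delta^{-1/2}$, $F=\sum_\theta F_\theta$, and $SF = (\sum_\theta|F_\theta|^2)^{1/2}$. For a ball $B \subseteq \R^n$ of radius $r$, let $\psi_B$ be an adapted Schwartz function with $|\psi_B| \geq 1$ on $B$ and Fourier support in $B_n(0,1/r)$. The Fourier support of $\psi_BF$ lies within $O(1/r)$ of the graph of $Q$. We slice it into translates of the graph and apply \eqref{eq:ST}, orthogonality, and H\"older's inequality:
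\begin{equation*}
\|F\|_{L^p(B)} \lesssim r^{-\frac l2}\|\psi_BF\|_{L^2} \lesssim r^{-\frac l2}\|\psi_BSF\|_{L^2} \lesssim r^{\frac d2-\frac np}\big\||\psi_B|^{\frac12}SF\big\|_{L^p}.
\end{equation*}
Summing the $p$th powers over a boundedly overlapping cover gives the estimate.

For optimality let each $\widehat{F_\theta}$ be a nonnegative bump function adapted to $\theta$ with integral one. Then $\|F\|_{L^p} \gtrsim r^d$, and
\begin{equation*}
SF(x,t)^2 \lesssim r^d\varphi(x/r,t/r), \qquad \varphi(x,t) = \int_{B_d(0,2)}(1+|x+A(t)\xi|)^{-2d}d\xi.
\end{equation*}
We have $\|\varphi(\cdot,t)\|_{L^1} \lesssim 1$ and $\|\varphi(\cdot,t)\|_{L^\infty} \lesssim \det(I+A(t)^2)^{-1/2}$. Hence
\begin{equation*}
\int_{\R^n}\varphi^{p/2} \lesssim \int_{\R^l}\det(I+A(t)^2)^{-\frac{p-2}{4}}dt.
\end{equation*}
Up to a constant, the last integral is the $p$th power of the $L^p$-norm of the extension of $e^{-|\xi|^2/2}$ from the whole graph. It is finite by \eqref{eq:ST}, summed over unit cubes. So $\|SF\|_{L^p} \lesssim r^{d/2+n/p}$, and $\|F\|_{L^p} \gtrsim r^{d/2-n/p}\|SF\|_{L^p}$.
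\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Applications}(ii)]
Let $\hat{f}$ be supported in $B_d(0,\lambda/2)$ with $\lambda \geq 1$, and write $f=h(\lambda\,\cdot)$. After rescaling, the times range over $[0,\lambda^2]^l$. For these times the kernel of the propagator, smoothly cut off to unit frequencies, decays rapidly outside $\{|x| \lesssim \lambda^2\}$. So we may localize $h$ to cubes of side $\lambda^2$. By \eqref{eq:ST} and H\"older's inequality,
\begin{equation}
\label{eq:LocalSmoothing}
\|E_Q\hat{h}\|_{L^p(\R^d\times[0,\lambda^2]^l)} \lesssim \lambda^{2d(\frac12-\frac1p)}\|h\|_{L^p}.
\end{equation}
Scaling back contributes the factor $\lambda^{-2l/p}$, which gives the bound $\lambda^{d-2n/p}\|f\|_{L^p}$. A Littlewood--Paley decomposition yields the estimate.

If $\det A(t) \not\equiv 0$, choose $t_0 \in (0,1)^l$ with $\det A(t_0) \neq 0$. Let $\hat{h} = \chi e^{-i\lambda^2\langle t_0,Q\rangle}$ with a bump function $\chi \geq 0$. Then $\|h\|_{L^2} \lesssim 1$ and $\|h\|_{L^\infty} \lesssim \lambda^{-d}$, while $|E_Q\hat{h}| \gtrsim 1$ near $(0,\lambda^2t_0)$. So \eqref{eq:LocalSmoothing} is sharp, and $s \geq d-2n/p$ is necessary.
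\end{proof}

\end{document}
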